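\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\ind}{ind}

\title{Milnor's rank of a closed manifold, up to a factor of five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
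\maketitle

\begin{abstract}
Adapting the gluing of bricks that Leitner and Riestenberg use for projective tori, we
determine the order of magnitude of Milnor's rank, the largest number of commuting,
everywhere independent vector fields on a closed manifold. Every closed parallelizable
$n$-manifold has rank at least $\lfloor n/5\rfloor-1$, and the vector fields can be taken real
analytic. For an arbitrary closed manifold the rank lies between $\lfloor\sigma/5\rfloor-1$ and
$\sigma$, where $\sigma$ is the largest dimension of a foliation with trivial tangent bundle. As a
consequence, for every $k$ there is a closed hyperbolic manifold with a locally free action of $\R^k$.
\end{abstract}

\section{Introduction}

The \emph{rank} of a closed smooth manifold $M$ is the largest number of commuting vector
fields on $M$ that are linearly independent at every point. Equivalently, it is the largest
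$k$ such that $\R^k$ acts locally freely on $M$. The $n$-torus has rank $n$, and by Hopf's
theorem a connected $M$ has positive rank exactly when $\chi(M)=0$. The invariant and the
problem of computing it are due to Milnor, and date from the early 1960s; see
\cite{Lim65}, \cite{TW16}.

The classical results are obstructions. Every closed orientable $3$-manifold is
parallelizable, yet Lima \cite{Lim65} proved that $S^3$ has rank $1$, and Rosenberg,
Roussarie and Weil \cite{RRW70} proved that only torus bundles have larger rank. Chatelet
and Rosenberg \cite{CR74} extended this rigidity to actions of $\R^{n-1}$ on $n$-manifolds.
The lower bounds that we know in the literature start from a symmetry or a fibration of $M$,
as in the mapping tori with which Turiel and Wasserman \cite{TW16} showed that the rank is
not additive. This leaves the size of the rank undecided, even for parallelizable manifolds.
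Can such a manifold have large dimension and rank $1$? Does negative curvature bound the
rank, as it does in dimension $3$? We show that both answers are negative.

\subsection*{Parallelizable manifolds}

\begin{theorem}\label{thm:parallel}
Let $M$ be a closed parallelizable manifold of dimension $n\ge10$. Then $M$ carries a
locally free real analytic action of $\R^k$, where $k=\lfloor n/5\rfloor-1$.
\end{theorem}

So the smallest rank of a closed parallelizable $n$-manifold grows linearly with $n$. There
is no hypothesis on the fundamental group, and this has the following consequences.

\begin{corollary}\label{cor:main}
\begin{enumerate}
\item For every odd $n\ge15$ there is a closed hyperbolic $n$-manifold of rank at least
$\lfloor n/5\rfloor-1$.
\item A compact Lie group $G$, regarded as a manifold, has rank at least
$\lfloor\dim G/5\rfloor-1$.
\item A closed parallelizable $n$-manifold has a Poisson structure of constant rank $2j$
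whenever $2\le 2j\le\lfloor n/5\rfloor-1$.
\end{enumerate}
\end{corollary}

Compact abelian groups behave very differently. A nontrivial circle action forces the
simplicial volume to vanish \cite{Gro82}, \cite{Yan82}, whereas by (1) a locally free action of
$\R^k$ does not, however large $k$ is. Likewise, a torus acting locally freely on
$\mathrm{SU}(m)$ has dimension at most $m-1$ \cite{All72}, whereas the bound in (2) is quadratic in $m$.

\subsection*{Arbitrary closed manifolds}

Let $\sigma(M)$ be the largest dimension of a smooth foliation of $M$ whose tangent bundle is
trivial. The orbits of a locally free action form such a foliation, so $\rank M\le\sigma(M)$. In
codimension at least $2$, Thurston \cite{Thu74} reduced the existence of such a foliation to a
lifting problem in homotopy theory. Our main result says that, up to a constant factor,
nothing else restricts the rank.

\begin{theorem}\label{thm:main}
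Let $M$ be a closed $n$-manifold with a smooth $p$-dimensional foliation whose tangent bundle
is trivial. If $5k\le p$ and $5k\le n-5$, then $M$ carries a smooth locally free action of
$\R^k$. In particular, every closed manifold satisfies
\[
  \lfloor\sigma(M)/5\rfloor-1\ \le\ \rank M\ \le\ \sigma(M).
\]
\end{theorem}

\subsection*{Bricks}

Leitner and Riestenberg \cite[Section 3]{LR26}, building on Benoist \cite{Ben94}, assemble closed
manifolds from \emph{bricks} on which an abelian group acts freely. Each face of a brick lies
at one end of a real coordinate, two bricks are joined along a face by a reflection, and
the ends decide which sequences of bricks are allowed. We take over this mechanism. Our
bricks are mapped to a product $\R^{a_0}\times\dots\times\R^{a_k}$ carrying one nowhere zero vector field
$X_i$ on each factor, and our coordinate is the time along $D=X_0+\dots+X_k$. If the faces are
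transverse to $D$, with matching ends, then $X_1,\dots,X_k$ extend across them
(Lemma~\ref{lem:realize}). A related reflection principle appears in \cite{ZM14}.

The main work is to cut a \emph{given} manifold into such bricks. The Gromov--Phillips theorem
provides the required charts outside finitely many discs, across which one coordinate jumps.
We choose the fields $X_i$ only after these discs are known, in such a way that each jump can
be traded for a sequence of three bricks. The first step is a variant of the folding
constructions of Po\'enaru \cite{Poe66} and Eliashberg \cite{Eli70}. Closing up a singularity along a
closed transversal is an idea from foliation theory \cite{Thu74}, \cite{EM98}, and our small solid
tori are inspired by the flows of Wilson \cite{Wil66} and Asimov \cite{Asi75}.

\begin{remark}
We do not compute the exact value of the rank, and our bounds exceed $1$ only for $n\ge15$.
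The number $5$ enters in Step~3 of Proposition~\ref{prop:walls}, and we do not claim that it is optimal.
\end{remark}

\subsection*{Organization}
Section~\ref{sec:prelim} introduces the local model. Section~\ref{sec:bricks} explains how bricks are
glued. Section~\ref{sec:jumps} constructs charts with jumps, and Section~\ref{sec:walls} constructs vector
fields transverse to many hypersurfaces. Section~\ref{sec:repair} replaces the jumps by bricks, and
Section~\ref{sec:proofs} deduces the results above.

\section{Preliminaries}\label{sec:prelim}

\subsection{The local model}

Manifolds and maps are smooth unless stated otherwise. We fix integers $k\ge1$ and $p\le n$ with
$5k\le p$ and $5k\le n-5$, and write
\[
  \R^n=\R^{a_0}\times\R^{a_1}\times\dots\times\R^{a_k},\qquad a_0=n-5k,\quad a_1=\dots=a_k=5 .
\]
Every factor has dimension at least $5$. A \emph{product system} is a tuple $(X_0,\dots,X_k)$,
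where $X_i$ is a nowhere zero vector field on $\R^{a_i}$. We regard the $X_i$ as vector fields
on $\R^n$ and put
\[
  D=X_0+X_1+\dots+X_k .
\]
The fields $X_1,\dots,X_k,D$ commute and are everywhere linearly independent.

\begin{definition}
A \emph{split structure} on an $n$-manifold, possibly with boundary, is a maximal atlas of local
embeddings into $\R^n=\R^{n-p}\times\R^p$ whose transition maps are locally of the form
$(w,w')\mapsto(h(w),w')$.
\end{definition}

These transition maps preserve $X_1,\dots,X_k$, since $5k\le p$. So, for any product system, a
manifold with a split structure carries $k$ commuting independent vector fields. When $p=n$,
a split structure is the same as an immersion into $\R^n$.

\subsection{Maps transverse to a foliation}

We use the following theorem, and only its statement about path components.

\begin{theorem}[Gromov \cite{Gro69}, Phillips \cite{Phi70}]\label{thm:GP}
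Let $\cG$ be a foliation of a manifold $Z$, with normal bundle $\nu$, and let $N$ be a manifold without
boundary and with no compact component. Taking the differential gives a weak homotopy equivalence from the space of
maps $N\to Z$ transverse to $\cG$ to the space of fibrewise surjective bundle maps $TN\to\nu$.
\end{theorem}

\section{Bricks and Their Gluings}\label{sec:bricks}

\subsection{Realizing a decomposition into bricks}

\begin{definition}\label{def:bricks}
Fix a product system. A \emph{brick decomposition} of a closed $n$-manifold $M$ consists of a closed
two-sided hypersurface, whose components are the \emph{faces}, and a split structure on the compact
manifold obtained by cutting $M$ along it, whose components are the \emph{bricks}. For each face $F$ we require:
\begin{enumerate}
\item on collars of the two sides of $F$, the split structure is induced by immersions
$\varphi_+,\varphi_-$ into $\R^n$ that agree on $F$;
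\item the fields $\varphi_\pm^*D$ are transverse to $F$, and either both point out of their bricks
or both point into them.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:realize}
If $M$ has a brick decomposition, then $M$ carries a locally free action of $\R^k$. If $p=n$,
the action can be taken real analytic.
\end{lemma}

\begin{proof}
Each brick carries the fields $X_1,\dots,X_k$. Let $F$ be a face, and suppose that $D$ points outward along
it; in the other case use $-D$. The flow of $\varphi_\pm^*D$ gives a collar $F\times(-r,0]$ on each side, with
$D=\partial_t$. In these coordinates $\varphi_+$ and $\varphi_-$ are the same map, which sends $(x,t)$ to the
image of $\varphi_\pm(x)$ under the time $t$ flow of $D$. Since $[X_i,D]=0$, on both collars we have
\[
  X_i=\overline X_i+c_i\,\partial_t\qquad(1\le i\le k),
\]
with the same vector fields $\overline X_i$ and functions $c_i$ on $F$. The $\overline X_i$ are everywhere
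independent, because $X_1,\dots,X_k,D$ are.

Attach $F\times(-e^r,e^r)$, with coordinate $s$, by $s=e^{-t}$ on one collar and $s=-e^{-t}$ on the other. On
both sides $\partial_t=-s\,\partial_s$, so $X_i$ extends smoothly as
\[
  \overline X_i-c_i\,s\,\partial_s .
\]
These fields commute where $s\ne0$, hence everywhere. They are independent, since their projections
to $F$ are. Doing this at every face only inserts cylinders $F\times[-1,1]$ into $M$, so the resulting
manifold is diffeomorphic to $M$. As it is compact, the fields generate a locally free action.

Now let $p=n$, so that each brick is immersed in $\R^n$. Approximate the $X_i$ on large balls by
polynomial vector fields. Give each face a real analytic structure, and approximate $\varphi_\pm|_F$ in
the $C^1$ topology by an analytic map $\varphi'$. Add to both $\varphi_\pm$ a cutoff multiple of
$\varphi'-\varphi_\pm|_F$, so that both restrict to $\varphi'$ on $F$. If the approximations are close, the maps remain
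immersions, the $X_i$ have no zeros on their images, and Definition~\ref{def:bricks} still holds. Pull back the
analytic structure of $\R^n$ to the bricks. The collars, the attaching maps and the vector fields above are then
analytic. The analytic structure obtained on $M$ is isomorphic to any other one \cite{Gra58}.
\end{proof}

\begin{remark}
The coordinate $t=-\log|s|$ tends to the same end of $\R$ on the two sides of $\{s=0\}$. In the terms of
\cite{LR26}, our faces are of logarithmic type, and constant. There, a chain crossing only such faces has to use the two
ends in turn. The same pattern occurs in Section~\ref{sec:repair}, where the middle brick has faces at both ends.
\end{remark}

\subsection{Step functions}

Our faces will be level sets of functions of the following kind.

\begin{definition}
A \emph{step function} for a vector field $V$ is a smooth function $u$ with values in $[0,1]$ such that
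$Vu<0$ wherever $0<u<1$.
\end{definition}

\begin{lemma}\label{lem:step}
\begin{enumerate}
\item If $u,v$ are step functions for $V$, so are $uv$ and $u\vee v=1-(1-u)(1-v)$.
\item A step function for $X_i$, regarded as a function on $\R^n$, is a step function for $D$.
\item Let $R$ be a compact domain with $V$ pointing outward along $\partial R$. Then there is a step
function equal to $1$ on $R$ and supported in any given neighborhood of $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A step function has $du=0$ where it equals $0$ or $1$, so $Vu\le0$ everywhere. If $0<uv<1$, then both
factors are positive and one is less than $1$, so $V(uv)=vVu+uVv<0$. The same argument applies to $(1-u)(1-v)$
and $-V$. Statement (2) is clear. For (3), take a decreasing function of the flow time on a thin outer collar of $\partial R$.
\end{proof}

\section{Split Structures with Jumps}\label{sec:jumps}

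We call coordinates $(x,z)\in\R^{n-1}\times\R$ on $\R^n$ \emph{adapted} if $z$ is one of the standard coordinates or
its negative, and $x$ consists of the others.

\begin{definition}\label{def:jump}
A \emph{split structure with jumps} on an $n$-manifold consists of:
\begin{enumerate}
\item finitely many disjoint boxes $Q=\Delta\times[-\delta,\delta]$ in its interior, where $\Delta\subset\R^{n-1}$ is a closed cube;
\item for each box, adapted coordinates and functions $\gamma,b\colon\R^{n-1}\to\R$ with $b\le0$ and $\supp b\subset\Int\Delta$;
\item a split structure on the complement of the sets $\supp b\times\{0\}$, induced in each box by $f_-$ for $t\le0$ and by
$f_+$ for $t\ge0$, where
\[
  f_-(x,t)=(x,\gamma(x)+t),\qquad f_+(x,t)=(x,\gamma(x)+b(x)+t).
\]
\end{enumerate}
\end{definition}

Let $S=S^{n-1}$. A \emph{front} is a cooriented embedding of $S$ in the interior of a manifold with a split structure.
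For two fronts we write $\iota\to\iota'$ if a neighborhood of $S\times[0,1]$ in $S\times\R$ has a split structure with jumps,
with all boxes in $S\times(0,1)$, whose germs along $S\times\{0\}$ and $S\times\{1\}$ are isomorphic to the germs along $\iota$ and
$\iota'$. The isomorphisms must respect the parametrizations by $S$ and the coorientations. By gluing cylinders, this
relation is transitive. It is unchanged if either front is reparametrized by a diffeomorphism of $S$ isotopic to the identity.

\begin{lemma}\label{lem:fronts}
Every front has a $C^1$-neighborhood in which any two fronts $\iota,\iota'$ satisfy $\iota\to\iota'$.
\end{lemma}

\begin{proof}
Identify a neighborhood of the given front with $S\times\R$. Near each point of $S$ there are a chart and adapted
coordinates in which $S\times\{0\}$ is a graph over a cube, cooriented by $\partial_z$. Choose a partition of unity
$\chi_1,\dots,\chi_m$ on $S$ with each $\chi_j$ supported in the interior of one such piece.

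Up to reparametrization, $\iota$ and $\iota'$ are the graphs of $C^1$-small functions $g,g'\colon S\to\R$. Take a small
constant $c>0$ with $c>g'-g$, and put $h_j=(g'-g-c)\chi_j\le0$. Starting from $g$, add in turn
\[
  \tfrac{c}{m+1},\quad h_1,\quad\tfrac{c}{m+1},\quad h_2,\quad\dots,\quad h_m,\quad\tfrac{c}{m+1}.
\]
We end at $g'$, and all intermediate functions are $C^1$-small. Each addition of a constant sweeps out a cylinder,
which inherits a split structure.

The graphs before and after the addition of $h_j$ coincide outside the $j$-th chart. In that chart they have equations
$z=\gamma(x)$ and $z=\gamma(x)+b(x)$, with $b\le0$ supported in the interior of the cube. Glue the two adjacent cylinders by
$(x,\gamma(x))\mapsto(x,\gamma(x)+b(x))$ in the chart, and by the identity elsewhere. With the collar coordinates given by
$f_\pm$, this creates one jump. As a diffeomorphism of $S$, the gluing map is $C^1$-close to the identity, hence isotopic to
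it. So the union of the $m+1$ cylinders shows that $\iota\to\iota'$.
\end{proof}

\begin{proposition}\label{prop:jumps}
If a closed $n$-manifold $M$ has a $p$-dimensional foliation $\cF$ with trivial tangent bundle, then $M$ has a split
structure with jumps.
\end{proposition}

\begin{proof}
We may assume that $M$ is connected. Let $\cG$ be the foliation of $M\times\R^p$ with leaves $L\times\{w'\}$, where $L$ is a
leaf of $\cF$. It has codimension $n$, and is locally defined by submersions $\pi\times\mathrm{id}$ to $\R^{n-p}\times\R^p$,
where $\pi$ defines $\cF$. Hence a map from an $n$-manifold that is transverse to $\cG$ induces a split structure.
Since $T\cF$ is trivial, there is an isomorphism $\Theta$ from $TM$ to the normal bundle of $\cG$ along $M\times\{0\}$.

Write $M=N_0\cup N_1$, where $N_1$ is an open ball, $N_0$ is the complement of a smaller closed ball, and
$N=N_0\cap N_1\cong S\times\R$. Coorient $S\times\{0\}$ towards the smaller ball. By Theorem~\ref{thm:GP}, there are transverse maps
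$\Phi_0$ on $N_0$ and $\Phi_1$ on $N_1$ whose differentials are homotopic to $\Theta$. By the same theorem, their restrictions to $N$
are joined by a path $\Phi_s$ of transverse maps. After shrinking $N$ we may take it smooth in $s$. Let $\iota_s$ be the front
$S\times\{0\}$ for the split structure induced by $\Phi_s$.

There is a unique vector field $\xi_s$ on $N$ such that $\partial_s\Phi_s+d\Phi_s(\xi_s)$ is tangent to $\cG$. Its flow, where
defined, carries the split structure at one time to the split structure at another, because $(\pi\times\mathrm{id})\circ\Phi_s$ is
constant along its trajectories. Thus, for $s'$ near $s$, the germ along $\iota_{s'}$ is isomorphic to the germ along a front close to
$\iota_s$ in the split structure at time $s$. Lemma~\ref{lem:fronts}, compactness of $[0,1]$ and transitivity give $\iota_0\to\iota_1$.

Cut $M$ along $S\times\{0\}$, use $\Phi_0$ and $\Phi_1$ on the two parts, and insert the cylinder given by $\iota_0\to\iota_1$.
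The gluings respect the parametrizations, so the result is diffeomorphic to $M$.
\end{proof}

\section{Vector Fields Transverse to Many Walls}\label{sec:walls}

In this section we work in a single factor $\R^a$, with $a\ge5$.

\begin{definition}
A \emph{wall} is a compact embedded cooriented hypersurface of $\R^a$, possibly with boundary. A \emph{system} is a finite
family $\cW$ of walls such that, at each point, the conormals of the walls through that point are linearly independent. We
write $|\cW|$ for the union of the walls. The system is \emph{admissible} if some nowhere zero vector field on $\R^a$ is
positively transverse to all its walls.
\end{definition}

For any system, a partition of unity gives a vector field $Y$ positively transverse to the walls. We can take $Y$ equal to a nonzero
constant outside a compact set, with finitely many nondegenerate zeros. Put
\[
  \zeta(Y)=\sum_{Y(x)=0}\ind_x(Y)\,[x],
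\]
a $0$-cycle of total degree zero in $\R^a\setminus|\cW|$.

\begin{lemma}\label{lem:index}
The system $\cW$ is admissible if and only if $\zeta(Y)=0$ in $H_0(\R^a\setminus|\cW|;\Z)$.
\end{lemma}

\begin{proof}
Let $X$ be nowhere zero and positively transverse to the walls. The linear homotopy from $X$ to $Y$ has no zeros on $|\cW|$. So the indices of
$Y$ sum to zero in each bounded component of the complement, and hence also in the unbounded one. Conversely, if the
indices sum to zero in a component, gather its zeros in an embedded ball inside that component and remove them by Hopf's
degree theorem.
\end{proof}

\begin{example}\label{ex:admissible}
A system of graphs over a coordinate hyperplane, all cooriented upward, is admissible: take a constant field. Call a domain
diffeomorphic to $S^1\times D^{a-1}$ a \emph{ring}. Its boundary, cooriented outward, is an admissible system, by
Lemma~\ref{lem:index} and the Poincar\'e--Hopf theorem.
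\end{example}

A union of admissible systems need not be admissible, since the walls may enclose a ball and all point out of it. The next
result corrects this without changing the shape of any one system. Call a diffeomorphism \emph{$\eta$-small} if it is the end
of an isotopy from the identity during which every point stays at distance less than $\eta$ from its initial position.

\begin{proposition}\label{prop:walls}
Let $\cW_1,\dots,\cW_m$ be admissible systems in $\R^a$, with $a\ge5$, and let $\eta>0$. There are $\eta$-small diffeomorphisms
$g_1,\dots,g_m$ of $\R^a$ such that $g_1\cW_1\cup\dots\cup g_m\cW_m$ is an admissible system.
\end{proposition}

\begin{proof}
By induction it suffices to treat two admissible systems $\cA$ and $\cB$, moving only $\cB$.

\emph{Step 1: general position.} Translate $\cB$ by a small generic vector, and put $A=|\cA|$ and $B=|\cB|$. By Sard's theorem,
$\cA\cup\cB$ is a system, and the walls of $\cA$ and their boundaries are transverse to the walls of $\cB$ and their boundaries.
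Call a point of $A\cap B$ \emph{regular} if it lies on exactly two walls, and in the interior of both. The regular points form a
submanifold of codimension $2$. The other points of $A\cap B$ lie in finitely many submanifolds of codimension at least $3$.

Near a regular point $x$, the two walls cut out four quadrants, labelled by signs according to the coorientations. They define a class
\[
  \kappa_x=[++]-[+-]-[-+]+[--]\ \in H_0\bigl(\R^a\setminus(A\cup B)\bigr).
\]

\emph{Step 2: the obstruction.} Choose $Y$ as above for $\cA\cup\cB$, and consider the Mayer--Vietoris sequence
\[
  H_1\bigl(\R^a\setminus(A\cap B)\bigr)\longrightarrow H_0\bigl(\R^a\setminus(A\cup B)\bigr)\longrightarrow
  H_0(\R^a\setminus A)\oplus H_0(\R^a\setminus B).
\]
By Lemma~\ref{lem:index}, applied to $\cA$ and to $\cB$, the class $\zeta(Y)$ comes from the first group. A generic disc spanning a loop
meets $A\cap B$ in finitely many regular points, so that group is generated by meridians of regular points. The meridian at $x$ maps
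to $\pm\kappa_x$. Hence
\begin{equation}\label{eq:obstruction}
  \zeta(Y)+\sum_jd_j\kappa_{x_j}=0
\end{equation}
for finitely many distinct regular points $x_j$ and integers $d_j$.

\emph{Step 3: a local move.} Let $x$ be a regular point and $d\in\Z$. Choose a small neighborhood $O=V\times[-2,2]$ of $x$ that meets
no other wall and no zero of $Y$, where $V$ is the unit ball of $\R^{a-1}$. We can choose the coordinates $(v,z)$ so that the wall of $\cA$ is
$\{z=0\}$, cooriented upward, and the wall of $\cB$ is $\{z=v_1\}$, cooriented downward.

Attach disjoint unknotted handles to the half-ball $\{v_1\le0\}$, in the interior of $V$: take $|d|$ handles of index $1$ if $d<0$, and $d$
handles of index $2$ otherwise. The resulting domain is connected and has Euler characteristic $1+d$. Its complement in $V$ is also connected,
because $\dim V\ge4$, so that the cores of the handles have codimension at least $2$. Write the domain as $\{\psi\le0\}$, where
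$\psi\colon V\to(-2,2)$ has $0$ as a regular value and equals $v_1$ near $\partial V$.

A vertical isotopy supported in $\Int O$, with end $g$, moves the wall $\{z=v_1\}$ to $\{z=\psi(v)\}$. The two walls are still transverse.
The new quadrants are
\[
  \{z>\max(0,\psi)\},\quad\{z<\min(0,\psi)\},\quad\{0<z<\psi\},\quad\{\psi<z<0\}.
\]
They are connected and agree with the old ones near $\partial O$. So the components of the complement of all the walls, before and
after the move, are in natural bijection.

Change $Y$ in $\Int O$ to a field $Y'$ with nondegenerate zeros that is positively transverse to the two walls. On each side of $\{z=0\}$ in $O$, the
indices of $Y'$ sum to zero, by the linear homotopy to $Y$. The same holds on each side of $\{z=\psi\}$, by the linear homotopy to $g_*Y$.
Therefore $\zeta(Y')=\zeta(Y)+d'\kappa_x$, where $d'$ is the sum of the indices in the quadrant $C=\{\psi\le z\le0\}$, whose label is $--$.

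The field $Y'$ points out of $C$ along both walls. After rounding corners, $d'$ is the degree of $Y'$ on $\partial C$, and $\chi(C)$ is the
degree of the outward normal. Their difference is determined near the points where these two vectors are opposite. Such points occur only
near $\partial O$, where nothing has changed. So $d'-\chi(C)$ has the same value as before the move, namely $0-1$. Since $C$ deformation
retracts onto $\{\psi\le0\}$, we have $\chi(C)=1+d$, and thus $d'=d$.

\emph{Step 4: conclusion.} Perform the move at each $x_j$, with $d=d_j$, in disjoint small neighborhoods. By \eqref{eq:obstruction} and
Lemma~\ref{lem:index}, the new system is admissible. If the translation and the neighborhoods are small enough, $\cB$ has been moved by an
$\eta$-small diffeomorphism.
\end{proof}

\section{Replacing a Jump by Bricks}\label{sec:repair}

\begin{proposition}\label{prop:repair}
If a closed manifold $M$ has a split structure with jumps, then it has a brick decomposition for some product system.
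\end{proposition}

We first outline the argument. At a jump, we approximate the graphs of $\gamma$ and $\gamma+b$ by staircases transverse to $D$. We complete the
upper staircase to the boundary of a thin domain $P$, which is the first brick. The second brick leads back from the upper staircase to the
lower one. The third is the complement of $P$, with its upper part pulled down to the lower staircase. These three pieces need not be connected,
which does no harm.

\begin{proof}
For each jump, in the notation of Definition~\ref{def:jump}, choose closed cubes with
\[
  \supp b\subset\Int\Delta_1,\qquad\Delta_1\subset\Int\Delta_2,\qquad\Delta_2\subset\Int\Delta .
\]
Put $\eps=\delta/100$, $Q_0=\Delta_2\times[-\delta/2,\delta/2]$, and
\[
  \Omega=\{(x,z):x\in\Delta,\ \gamma(x)+b(x)-\delta\le z\le\gamma(x)+\delta\}\subset\R^n .
\]
On $Q\setminus Q_0$ the maps $f_\pm$ combine to a single immersion $f$. We use two small constants. The constant $\rho$ depends only on the jumps,
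and $\eta<\rho$ depends on the jumps and on the rings chosen below.

\emph{Step 1: the product system.} Let $K_0\times\dots\times K_k$ be a product of closed balls containing all the sets $\Omega$. Cover each $K_i$ by the
interiors of finitely many rings of diameter less than $\rho$. Take $\eta$ so small that every ball of radius $2\eta$ centered in $K_i$ lies in one of them.

Consider a jump, and suppose that its coordinate $z$ belongs to the factor $\R^{a_i}$. Write $x=(y,q)$, where $(y,z)\in\R^{a_i}$ and $q$ lies in the
product of the other factors. A \emph{cell} is a product of rings, one from each of these other factors. Pick a point $q_c$ in each cell $c$. For each
cell and each of the two functions
\[
  \Gamma=\gamma,\qquad\Gamma=\gamma+b+3\eps,
\]
let $W_{\Gamma,c}\subset\R^{a_i}$ be the graph $z=\Gamma(y,q_c)+r_{\Gamma,c}$ over a large closed ball, cooriented upward. Here the $r_{\Gamma,c}$ are generic
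constants of absolute value less than $\rho$. By Sard's theorem these walls form a system, which is admissible by Example~\ref{ex:admissible}.

In each factor, apply Proposition~\ref{prop:walls} to the following admissible systems: the boundary of each ring, taken separately, and the system of
each jump whose coordinate $z$ belongs to that factor. We obtain nowhere zero fields $X_i$ positively transverse to all the moved walls. This is our
product system.

From now on we fix one jump. Let $g$ be the diffeomorphism of $\R^{a_i}$ that moves its system, let $G$ be the product of $g$ with the identity of the other
factors, and put
\[
  \widetilde D=G^*D=g^*X_i+\sum_{j\ne i}X_j .
\]
Then $g^*X_i$ is positively transverse to the walls $W_{\Gamma,c}$ themselves. Use the moved rings in the factors $j\ne i$, and their images under $g^{-1}$ in the
factor $i$. These rings still cover the balls $K_j$, they have diameter less than $5\rho$, and the summands of $\widetilde D$ point out of them.

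\emph{Step 2: three step functions.} By Lemma~\ref{lem:step}, each cell $c$ gives a step function $v_c(q)$ for $\widetilde D$, equal to $1$ on the moved cell and
supported close to it. Let $u_{\Gamma,c}(y,z)$ be a nonincreasing function of the height above $W_{\Gamma,c}$, which passes from $1$ to $0$, with negative
derivative, in a thin layer around the wall. If the layer is thin enough, this is a step function for $\widetilde D$ near $\Delta\times\R$. Hence so is
\[
  U_\Gamma=\bigvee_cu_{\Gamma,c}\,v_c .
\]
For $x\in\Delta$, some $v_c(q)$ equals $1$. Moreover, if $\rho$ is small, then for every $c$ with $v_c(q)>0$ the height of $W_{\Gamma,c}$ over $y$ is within $\eps/2$ of
$\Gamma(x)$. So on $\Delta\times\R$ we have
\begin{equation}\label{eq:staircase}
  \partial_zU_\Gamma\le0,\qquad U_\Gamma=1\ \text{ for }z\le\Gamma-\eps,\qquad U_\Gamma=0\ \text{ for }z\ge\Gamma+\eps .
\end{equation}

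Products of rings from all $k+1$ factors also give step functions with small support. Applying $\vee$ to those whose support meets the slab
$\{x\in\Delta_1,\ |z-\gamma|\le2\eps\}$ gives a step function $U_0$ equal to $1$ on this slab. If $\rho$ is small, $U_0$ is supported in
$\{x\in\Int\Delta_2,\ |z-\gamma|<3\eps\}$. We will use the three step functions
\[
  U^{\rm top}=U_\gamma,\qquad U^{\rm bot}=U_\gamma\,U_{\gamma+b+3\eps},\qquad U^{P}=U_\gamma\,U_0 .
\]

\emph{Step 3: the transversals.} By compactness there is $\lambda>0$ such that, on $\Omega$, we have $|\lambda z|<1/4$, and each of these three functions $U$ satisfies
$\widetilde D(U-\lambda z)<0$ wherever $1/4\le U\le3/4$. The level sets $\{U-\lambda z=1/2\}\cap\Omega$ are then transverse to $\widetilde D$.

For the first two functions, $\partial_z(U-\lambda z)<0$. So the level sets are the graphs of smooth functions on $\Delta$, which we call $\tau$ for
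$U^{\rm top}$ and $\beta$ for $U^{\rm bot}$, and $\widetilde D$ crosses both upward. From \eqref{eq:staircase} and $b\le0$ we get
\begin{equation}\label{eq:graphs}
  \beta\le\tau,\qquad|\tau-\gamma|\le\eps,\qquad-\eps\le\beta-\gamma-b\le4\eps .
\end{equation}
If $b(x)=0$, then $U^{\rm bot}=U^{\rm top}$ on the vertical line over $x$, so $\beta(x)=\tau(x)$.

Let $P=\{U^P-\lambda z\ge1/2\}\cap\Omega$. This is a compact domain contained in the support of $U_0$. Its boundary $\Sigma$ is a closed hypersurface along which
$\widetilde D$ points outward. On $\{x\in\Delta_1,\ z\ge\gamma-2\eps\}$ we have $U^P=U^{\rm top}$, so
\begin{equation}\label{eq:P}
  P\cap\{x\in\Delta_1,\ z\ge\gamma-2\eps\}=\{x\in\Delta_1,\ \gamma-2\eps\le z\le\tau\}.
\end{equation}
In particular, $\Sigma$ contains the graph of $\tau$ over $\Delta_1$.

\emph{Step 4: the bricks.} Identify $Q$ with $f_-(Q)\subset\R^n$, so that $P\subset\Int Q_0$, and put $E=Q\setminus\Int P$. Choose a smooth function
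$\omega\colon[0,\infty)\to[0,1]$ with $\omega(0)=1$, with $\omega=0$ on $[\delta/4,\infty)$, and with $|\omega'|\le5/\delta$. Define $\theta\colon E\to\R^n$ by
\[
  \theta(x,z)=\bigl(x,\ z+b+(\beta-\tau-b)\,\omega(z-\tau)\bigr)\qquad\text{if }x\in\Delta_1\text{ and }z\ge\tau(x),
\]
where $b,\beta,\tau$ are evaluated at $x$, and by $\theta(x,z)=(x,z)$ elsewhere. The formula gives the identity where $b(x)=0$. Over $\Int\Delta_1$, the set
where it is used is open and closed in $E$, by \eqref{eq:P}. So $\theta$ is smooth. By \eqref{eq:graphs} we have $|\beta-\tau-b|\le5\eps$, so the last component
of $\theta$ has $z$-derivative at least $3/4$. Thus $\theta$ is an immersion. It agrees with $f$ outside $Q_0$.

On $\Sigma$ we have $\theta(e)=e-d(e)\,\partial_z$, where the smooth function $d\ge0$ equals $\tau-\beta$ on the graph of $\tau$ over $\Delta_1$, and vanishes
elsewhere. So $\theta$ maps this graph onto the graph of $\beta$ and fixes the rest of $\Sigma$. It follows that $\theta^*\widetilde D$ points into $E$ along $\Sigma$.

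Choose a vector field $\xi$ along $\Sigma$ that points out of $P$ and equals $\partial_z$ near $\supp d$. For small $\mu>0$ define
\[
  \theta'\colon\Sigma\times[0,1]\to\R^n,\qquad\theta'(e,s)=e+\bigl(s\mu-(1-s)\,d(e)\bigr)\,\xi(e).
\]
Near $\supp d$ this map preserves $x$ and has $\partial z/\partial s=\mu+d>0$. Elsewhere it parametrizes a thin collar of $\Sigma$. So it is an immersion.
It agrees with $\theta|_\Sigma$ at $s=0$, and is $C^1$-close to the inclusion of $\Sigma$ at $s=1$. At both ends, the pullback of $\widetilde D$ points in the direction of
increasing $s$. Finally, let $\theta''\colon P\to\R^n$ be an embedding close to the inclusion with $\theta''(e)=e+\mu\xi(e)$ on $\Sigma$.

Glue $E$, $\Sigma\times[0,1]$ and $P$, in this order, by the identity of $\Sigma$. The result is diffeomorphic to $Q$, by a map equal to the identity outside a compact
subset of $\Int Q_0$. The three immersions combine to a map $\varphi\colon Q\to\R^n$ that equals $f$ outside $Q_0$. Along $\Sigma\times\{0\}$ the pullback of
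$\widetilde D$ points into both adjacent pieces, and along $\Sigma\times\{1\}$ it points out of both. Hence $G\circ\varphi$ satisfies conditions (1) and (2) of
Definition~\ref{def:bricks} for the field $D$.

\emph{Step 5: the boundary of the box.} Near $\partial Q$ the map $G\circ\varphi$ equals $G\circ f$, and we must change it to $f$. Fix a box $Q_1$, independent of
$\eta$, with $Q_0\subset\Int Q_1$ and $Q_1\subset\Int Q$. Let $G_s$ be the small isotopy from the identity to $G$. On a fixed thin neighborhood of $\partial Q_1$ put
\[
  H_s=f_+^{-1}G_sf_+\quad\text{for }t\ge0,\qquad H_s=f_-^{-1}G_sf_-\quad\text{for }t\le0 .
\]
If $\eta$ is small, the two formulas agree near $t=0$, since $b$ vanishes outside $\Delta_1$. Each $H_s$ is then an embedding into $\Int Q\setminus Q_0$: it is an
embedding on balls of a radius independent of $\eta$, and it moves points by much less than this radius. Also $f\circ H_s=G_s\circ f$.

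By the isotopy extension theorem, there is a diffeomorphism $H$ of $Q$, compactly supported in $\Int Q\setminus Q_0$, that equals $H_1$ near $\partial Q_1$. Use
$G\circ\varphi$ on $Q_1$ and the immersion $f\circ H$ on $Q\setminus Q_1$. These maps agree near $\partial Q_1$, and the second equals $f$ near $\partial Q$.

Carry out Steps 2--5 in each of the disjoint boxes, and keep the given split structure outside them. The result is a brick decomposition of $M$ for the
product system of Step~1.
\end{proof}

\section{Proofs of the Main Results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $k\ge1$. By Proposition~\ref{prop:jumps}, $M$ has a split structure with jumps. By Proposition~\ref{prop:repair} it has a brick decomposition,
and Lemma~\ref{lem:realize} gives the action. For the lower bound on the rank, take $p=\sigma(M)$ and $k=\lfloor p/5\rfloor-1$, so that $5k\le p-5\le n-5$. The upper
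bound was noted in the introduction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:parallel}]
Use the same argument with $p=n$ and the foliation whose leaves are the components of $M$. In this case Lemma~\ref{lem:realize} gives a real analytic action.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
(1) By Theorem~\ref{thm:parallel}, it suffices to find a closed parallelizable hyperbolic $n$-manifold. Millson \cite{Mil76} constructed closed hyperbolic
$n$-manifolds with positive first Betti number. By Sullivan \cite{Sul79}, using \cite{DS75}, every closed hyperbolic manifold has a stably parallelizable finite
cover. So there is a connected, stably parallelizable, closed hyperbolic $n$-manifold $M'$ with $b_1(M')>0$, and it has a connected double cover $M$.

A trivialization of $TM'\oplus\R$ exhibits $TM'$ as the pullback of $TS^n$ by a map $M'\to S^n$. Hence $TM$ is the pullback of $TS^n$ by a map of even degree.
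By Hopf's theorem, this map factors up to homotopy through a self-map of $S^n$ of even degree. For odd $n$, the class of $TS^n$ in $\pi_{n-1}(\mathrm{SO}(n))$ has
order at most $2$ \cite[\S23]{Ste51}. So $TM$ is trivial.

(2) Lie groups are parallelizable.

(3) If $X_1,\dots,X_{2j}$ commute and are everywhere independent, then $X_1\wedge X_2+\dots+X_{2j-1}\wedge X_{2j}$ is a Poisson bivector of constant rank $2j$.
\end{proof}

\end{document}
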